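\documentclass[a4paper]{article}

\usepackage[centertags]{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Teo}[Def]{Theorem}
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Exa}[Def]{Example}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\cL}{\mathcal{L}}

\title{Irrational triangles and equimultiple linear systems\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every characteristic and for every $e$, the plane curves of degree $d$ with $11$, $13$, $15$ or $21$ general points of multiplicity $e$ form a regular system, with one possible exception: if $3$ divides $d$, a system expected to be empty might consist of a single curve. For $13$ and $21$ points the exception is ruled out in characteristic zero or at least $d/3$. The proof passes to the monomials in a triangle whose irrational slope makes the lattice point counts exact.
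\end{abstract}

\section{Introduction}
\label{sec:intro}

Fix $n$ general points in the projective plane over an algebraically closed field $k$, and positive integers $d$ and $e$. Let $\cL$ be the linear system of curves of degree $d$ having multiplicity at least $e$ at each of the points. A count of conditions gives
\[
\dim \cL\ \ge\ v:=\frac{d(d+3)}{2}-n\,\frac{e(e+1)}{2},
\]
and $\cL$ is \emph{regular} if $\dim\cL=\max\{v,-1\}$. The conjectures of Segre, Harbourne, Gimigliano and Hirschowitz (see \cite{CM01}) predict regularity for all $d$ and $e$ as soon as $n\ge 9$.

J.~Ro\'e \cite{Roe06} proved this prediction, in arbitrary characteristic, when $n\ge 4e^2$. For a given $n$ his theorem covers finitely many multiplicities; for $n\le 21$, at most $e\le 2$. Here we drop the bound on $e$ for four nonsquare values of $n$, still in arbitrary characteristic.

\begin{Teo}
\label{thm:main}
Let $n\in\{11,13,15,21\}$, let $d,e$ be positive integers, and let $k$ have any characteristic.
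\begin{enumerate}
\item If $v\ge 0$, or if $3$ does not divide $d$, then $\cL$ is regular.
\item If $v<0$ and $3$ divides $d$, then $\cL$ contains at most one curve. It is empty if $n\in\{13,21\}$ and the characteristic of $k$ is zero or at least $d/3$.
\end{enumerate}
\end{Teo}

If $3\mid d$ then $\binom{d+2}{2}\equiv 1 \pmod 3$, whereas $\binom{e+1}{2}\equiv 0$ or $1 \pmod 3$. So for $n=11,15,21$ the value $v=-1$ never falls under the second case. For $n=11$ and $13$ we prove the same statements for infinitely near points, and for multiplicities that differ by one (theorem \ref{thm:clusters}).

The result falls short of the conjecture in two respects. It does not reach other values of $n$, such as $10$, $12$ or $14$. And the single curve in the second case, which should never exist, is not excluded for $n=11,15$, nor for $n=13,21$ in small characteristic. Remark \ref{rem:limit} shows where the argument stops.

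Let us compare with earlier work. In characteristic zero, regularity in all degrees is known for $n\ge 9$ when $e\le 42$ (M.~Dumnicki \cite{Dum07}), and for all $e$ when $n$ is a square (L.~\'Evain \cite{Eva07}, C.~Ciliberto and R.~Miranda \cite{CM06}, Ro\'e \cite{Roe06}). For small nonsquare $n$, Ciliberto--Miranda \cite{CM11} and I.~Petrakiev \cite{Pet12} treat ranges of the ratio $d/e$. The system with $(n,d,e)=(11,627,189)$, which has $v=0$ and is left open in \cite{Pet12}, is regular by theorem \ref{thm:main}.

Nagata's conjecture, that $\cL$ is empty if $n\ge 10$ and $d\le e\sqrt n$, has recently been proved by OpenAI \cite{OAI26a}; see J.~Tevelev \cite{Tev26} for an exposition, and A.~Ito \cite{Ito26} and R.~Matsumoto \cite{Mat26} for arbitrary characteristic. In characteristic zero, Kawamata--Viehweg vanishing then gives regularity for $d+3>(e+1)\sqrt n$ as well. What remains is the window
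\[
e\sqrt n<d\le e\sqrt n+\sqrt n-3,
\]
which for nonsquare $n$ contains an integer $d$ for a positive proportion of all $e$. The content of theorem \ref{thm:main} lies in this window.

\subsection{Monomial limits}

We start as in the proofs of Nagata's conjecture. The polynomials of degree at most $d$ degenerate to the monomials in a triangle with a horizontal side, and the slope $\alpha$ of a second side can be varied. This idea is due to OpenAI \cite{OAI26a}, \cite{OAI26b}. The triangle is the one in \cite{Tev26}, and we obtain it as in \cite{Ito26}, from the valuations at the node of a cubic studied in \cite{CFKLRS17}. In those proofs the columns of the triangle are pushed down once, and the resulting rows are estimated. Rounding errors of both signs occur, which do not affect Nagata's inequality but prevent one from finding the dimension of $\cL$.

What we add is a different choice of $\alpha$, followed by a second compression. We choose $\alpha$ so that the two irrational sides are an integer distance apart, both along each row and along each column. The first compression then replaces them by one irrational side and one rational side, with no rounding error. After the second compression, in another direction, the rows are intervals whose real lengths form an arithmetic progression with integer difference. Either every row is long enough for the conditions imposed on it, or none is too long, and this gives maximal rank. Similar integrality conditions appear in the work of D.~Cristofaro-Gardiner, T.~X.~Li and R.~Stanley \cite{CLS19} on Ehrhart functions of irrational triangles.

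When $3$ divides $d$ the top vertex of the triangle is a lattice point. It escapes this count, and accounts for the second case of theorem \ref{thm:main}.

\section{Algebraic approach to monomial limits}
\label{sec:method}

The tools in this section are essentially known: see \cite{Ito26} for initial monomials and compression, \cite{Dum07} for cutting, and \cite{Ito26}, \cite{Mat26} for points on a line. We give the proofs, because we need them for ranks, for schemes other than fat points, and in every characteristic.

\subsection{Generic rank}

A \emph{type} is a finite list $\I=(I_1,\dots,I_s)$ of ideals of finite colength in $R=k[[u_1,u_2]]$. The sum of the colengths is $\len \I$. A \emph{placement} of $\I$ is a list of pairs $\varphi_i\in R^2$, each with nonzero Jacobian determinant at the origin. Substitution of $\varphi_i$ for $(x,y)$ identifies $R$ with the completed local ring of the affine plane at $p_i=\varphi_i(0)$.

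Let $V\subset k(x,y)$ be a finite-dimensional space of functions regular at the $p_i$, and consider
\[
\rho:V\longrightarrow \bigoplus_i R/I_i,\qquad f\longmapsto (f\circ\varphi_i)_i .
\]
The entries of a matrix of $\rho$ are rational functions of finitely many coefficients of the $\varphi_i$. Hence the rank of $\rho$ takes its largest value on a dense open set of placements. We call this value $\rk(V,\I)$. In a general placement the $p_i$ are distinct and avoid any given curve, and $\rho$ is the restriction to a zero-dimensional scheme.

Write $P_d$ for the polynomials of degree at most $d$. If $\I$ consists of $n$ copies of $(u_1,u_2)^e$, then $\dim\cL=\dim P_d-\rk(P_d,\I)-1$.

\begin{Lem}
\label{lem:rank}
\begin{enumerate}
\item $\rk(fV,\I)=\rk(V,\I)$ for every nonzero $f\in k(x,y)$.
\item If $\Psi$ is a rational self-map of the plane whose Jacobian determinant is not identically zero, then $\rk(\Psi^*V,\I)\le \rk(V,\I)$. Equality holds if $\Psi$ is birational.
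\item Let $f_1,\dots,f_N\in k(x,y,t)$ have denominators not divisible by $t$, and let $V_\tau$ be their span at $t=\tau$. Then $\rk(V_0,\I)\le\rk(V_\tau,\I)$ for all but finitely many $\tau\in k$.
\end{enumerate}
\end{Lem}

\begin{proof}
For a general placement, $f$ is a unit at every $p_i$, and the $\Psi\circ\varphi_i$ form a placement again. This gives the first two claims. For the third, take a placement that computes $\rk(V_0,\I)$ and avoids the zeros of the denominators at $t=0$. The matrix of $\rho$ on $f_1,\dots,f_N$ is then regular at $t=0$, and a minor that is nonzero at $0$ is nonzero at almost all $\tau$.
\end{proof}

For a finite set $S\subset\Z^2$, let $V(S)$ be the span of the monomials $x^ay^h$ with $(a,h)\in S$, and put $\rk(S,\I)=\rk(V(S),\I)$. By lemma \ref{lem:rank}, this number is invariant under affine automorphisms of $\Z^2$. The \emph{columns} of $S$ are obtained by fixing the first coordinate, and the \emph{rows} by fixing the second. An \emph{interval} of integers is allowed to be empty.

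\subsection{Compressing and cutting}

\begin{Lem}
\label{lem:compress}
Let $V=\bigoplus_{a\in\Z}x^aW_a$ be finite-dimensional, with $W_a\subset k[y,y^{-1}]$. Assume that no nonzero element of $W_a$ vanishes to order $\ge\dim W_a$ at $y=1$. Then $\rk(V,\I)\ge\rk(S',\I)$, where
\[
S'=\{(a,h)\in\Z^2\ |\ 0\le h<\dim W_a\}.
\]
The assumption holds for $V=V(S)$ if every column of $S$ is an interval.
\end{Lem}

We call $S'$ the \emph{compression} of $V$, or of $S$.

\begin{proof}
By assumption $W_a$ has a basis $w_{a,h}$, $0\le h<\dim W_a$, such that the expansion of $w_{a,h}$ at $y=1$ begins with $(y-1)^h$. For $t\neq0$, the functions $t^{-h}x^aw_{a,h}(1+ty)$ span the pullback of $V$ by an automorphism of the plane. At $t=0$ they become the $x^ay^h$, so lemma \ref{lem:rank} applies. If a column of $S$ is an interval, then $W_a$ is a power of $y$ times the space of polynomials of degree less than $\dim W_a$, and the assumption is clear.
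\end{proof}

\begin{Lem}
\label{lem:cut}
Suppose that $S=S_1\sqcup S_2$, and that some real affine function is positive on $S_1$ and negative on $S_2$. If $\I$ is the concatenation of $\I_1$ and $\I_2$, then
\[
\rk(S,\I)\ge \rk(S_1,\I_1)+\rk(S_2,\I_2).
\]
\end{Lem}

\begin{proof}
As $S$ is finite, we may take the function $\lambda(a,h)=\lambda_0+\lambda_1a+\lambda_2h$ to have integer coefficients. Choose general placements of $\I_1$ and $\I_2$, and compose the second with $(x,y)\mapsto(t^{\lambda_1}x,t^{\lambda_2}y)$. After rescaling the second summand of the target by $t^{\lambda_0}$, the monomial with exponent $m$ has image $(A_m,t^{\lambda(m)}B_m)$, where $A_m$ and $B_m$ do not depend on $t$. Divide this vector by $t^{\lambda(m)}$ when $m\in S_2$. At $t=0$ the vectors become $(A_m,0)$ for $m\in S_1$ and $(0,B_m)$ for $m\in S_2$. The claim follows by semicontinuity.
\end{proof}

\subsection{Balanced types}

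We write $z_+=\max\{z,0\}$.

\begin{Def}
A type is \emph{balanced, of order $r$ and weight $M$}, if its ideals are $I_i=(u_1^{n_i},u_2)^{e_i}$ for positive integers $n_i,e_i$ with
\[
\sum n_i=r,\qquad \sum n_ie_i=M,\qquad |e_i-e_j|\le1\ \text{ for all } i,j.
\]
\end{Def}

The ideal $I_i$ defines $n_i$ consecutive infinitely near points on a smooth branch, each of multiplicity $e_i$. For an integer $g$, no two of the numbers $e_i-g$ have opposite signs. Therefore
\begin{equation}
\label{eq:length}
\sum_i n_i(e_i-g)_+=(M-rg)_+,\qquad \len\I=\sum_{g\ge0}(M-rg)_+ .
\end{equation}

\begin{Lem}
\label{lem:rows}
Let $S\subset\Z\times\Z_{\ge0}$ be a finite set whose row $g$ is an interval with $\ell_g$ elements, for every $g\ge 0$. If $\I$ is balanced of order $r$ and weight $M$, then
\[
\rk(S,\I)\ge\sum_{g\ge0}\min\{\ell_g,(M-rg)_+\}.
\]
\end{Lem}

\begin{proof}
Use the placement $\varphi_i=(x_i+u_1,u_2)$, with distinct nonzero $x_i\in k$. Then $\rho$ preserves the grading by the exponent of $y$. In degree $g$ it is reduction modulo $\prod_i(x-x_i)^{n_i(e_i-g)_+}$, applied to the span of $\ell_g$ consecutive powers of $x$. This polynomial is prime to $x$, and has degree $(M-rg)_+$ by \eqref{eq:length}. So the rank in degree $g$ is $\min\{\ell_g,(M-rg)_+\}$.
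\end{proof}

\subsection{A triangle for plane curves}

From now on $d\ge1$ and $\kappa=d/3$.

\begin{Pro}
\label{pro:triangle}
Let $\alpha$ be irrational, $0<\alpha<1$, and put
\[
T=\{(a,j)\in\Z^2\ |\ j\ge0,\ \ \alpha(\kappa-j)\le a\le(\alpha+9)(\kappa-j)\}.
\]
Then $\#T=\dim P_d$, and $\rk(P_d,\I)\ge\rk(T,\I)$ for every type $\I$.
\end{Pro}

\begin{proof}
For $0\le j<\kappa$, row $j$ of $T$ consists of the integers in a real interval of length $3d-9j$ with irrational endpoints, so it has $3d-9j$ elements. If $3\mid d$ there is one more point, $(0,\kappa)$. Since $\dim P_m-\dim P_{m-3}=3m$ for $m\ge1$, and $\dim P_0=1$, we get $\#T=\dim P_d$.

The cubic $F=xy+x^3+y^3$ is irreducible in every characteristic, because its homogenization is linear in the third variable, with coprime coefficients. It has an ordinary node at the origin. So there is a formal change of coordinates $f\mapsto\hat f$ of $k[[x,y]]$ with $\hat F=xy$.

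Give $x$ weight $1/\alpha$ and $y$ weight $1/(9-\alpha)$. Distinct monomials have distinct weights. For a nonzero series, the \emph{initial exponent} is the exponent of its monomial of least weight, and $w$ denotes that weight. By Gaussian elimination, $P_d$ has a basis $f_1,\dots,f_N$ such that the $\hat f_i$ have distinct initial exponents. We now find these exponents.

Write a nonzero $f\in P_d$ as $F^{j_0}G$, with $F\nmid G$. B\'ezout's theorem gives
\[
9w(\hat G)=\alpha\, w(\hat G)+(9-\alpha)\,w(\hat G)\le\ord\hat G(x,0)+\ord\hat G(0,y)\le3(d-3j_0),
\]
that is, $w(\hat G)\le\kappa-j_0$. Write the initial exponent of $\hat G$ as $(l+m_1,l+m_2)$, with $l,m_1,m_2\ge0$ and $m_1m_2=0$, and put $j=j_0+l$. Since $w(xy)>1$, we have $w(x^{m_1}y^{m_2})\le\kappa-j$. Hence the initial exponent of $\hat f$ belongs to
\[
Q=\Bigl\{(j+m_1,j+m_2)\ \Big|\ j,m_1,m_2\in\Z_{\ge0},\ m_1m_2=0,\ \frac{m_1}{\alpha}+\frac{m_2}{9-\alpha}\le\kappa-j\Bigr\}.
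\]
Setting $i=m_2-m_1$ gives a bijection from $Q$ to
\[
Q'=\{(i,j)\in\Z^2\ |\ j\ge0,\ \ -\alpha(\kappa-j)\le i\le(9-\alpha)(\kappa-j)\},
\]
and the affine automorphism $(i,j)\mapsto(3d-9j-i,j)$ of $\Z^2$ carries $Q'$ to $T$. Thus $\#Q=N$, and the initial exponents of the $\hat f_i$ are exactly the points of $Q$.

Truncate the formal change of coordinates to a polynomial map $\Psi$, at an order so high that $\Psi^*f_i$ and $\hat f_i$ have the same initial exponent for all $i$. Choose positive integers $\omega_1,\omega_2$ whose ratio is close enough to that of the two weights. Then $(\Psi^*f_i)(t^{\omega_1}x,t^{\omega_2}y)$, divided by a suitable power of $t$, specializes at $t=0$ to the initial term of $\hat f_i$. By lemma \ref{lem:rank}, $\rk(P_d,\I)\ge\rk(Q,\I)$.

Finally, apply the automorphism $(z_1,z_2)\mapsto(z_2-z_1,z_1)$ to $Q$. The columns of the image are intervals, and its compression is $Q'$. Lemma \ref{lem:compress} gives $\rk(Q,\I)\ge\rk(Q',\I)=\rk(T,\I)$.
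\end{proof}

\section{Proof of theorem \ref{thm:main}}
\label{sec:proof}

To each of the four values of $n$ we attach integers as follows.
\[
\begin{array}{c|ccccc}
n & q & r & D & c & b\\ \hline
11 & 1 & 11 & 9 & 2 & 1\\
13 & 1 & 13 & 9 & 1 & 2\\
15 & 3 & 5 & 3 & 2 & 1\\
21 & 3 & 7 & 3 & 1 & 2
\end{array}
\]
In every case
\[
n=qr,\qquad qD=9,\qquad bc=2,\qquad r=D+2b .
\]
The points will be divided into $q$ groups of $r$, and the triangle into $q$ sectors. We prove the following stronger form of theorem \ref{thm:main}.

\begin{Teo}
\label{thm:clusters}
Let $\I$ be the concatenation of $q$ balanced types of order $r$ and of the same weight. Put
\[
\chi=\dim P_d-\len\I,\qquad \nu=\dim P_d-\rk(P_d,\I).
\]
\begin{enumerate}
\item If $3\nmid d$, then $\nu=\max\{\chi,0\}$.
\item If $3\mid d$, then $\nu\le\max\{\chi,1\}$.
\item If $c=1$ and the characteristic of $k$ is zero or at least $d/3$, then $\nu=\max\{\chi,0\}$.
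\end{enumerate}
\end{Teo}

If all the ideals are $(u_1,u_2)^e$, then $\chi=v+1$ and $\nu=\dim\cL+1$. As $\nu\ge\max\{\chi,0\}$ always holds, theorem \ref{thm:main} follows.

For $n=11$ and $13$ the statement also covers distinct points with multiplicities in $\{e,e+1\}$. It covers as well all the consistent equimultiple clusters considered in \cite[section 3]{Roe06}. Indeed, in such a cluster at most one point is proximate to any given point, so the cluster is a union of chains along smooth branches.

Section \ref{sec:sector} proves maximal rank for one sector without its vertex, and section \ref{sec:vertex} adds the vertex when $c=1$. The sectors are assembled in section \ref{sec:end}.

\subsection{Two compressions of a sector}
\label{sec:sector}

Let $\alpha$ be the positive root of
\[
c\,\alpha(\alpha+D)=D .
\]
Then $0<\alpha<1$ and $2\alpha+D=\sqrt{Dr}$. Since $Dr$ is $99$, $117$, $15$ or $21$, the number $\alpha$ is irrational. Put $\theta=1/(\alpha+D)$ and $\sigma=1+b\theta$. The equation for $\alpha$ says that $1/\alpha=\theta+c$. Together with $bc=2$, this gives
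\begin{equation}
\label{eq:identities}
\alpha\theta=1-c\alpha,\qquad c\sigma-\theta=\frac1\alpha,\qquad \alpha\sigma=b-\alpha,\qquad \frac\sigma\theta=\alpha+D+b .
\end{equation}
Consider the open sector
\[
S=\{(a,j)\in\Z^2\ |\ j\ge0,\ \ \alpha(\kappa-j)<a<(\alpha+D)(\kappa-j)\}.
\]

\begin{Lem}
\label{lem:first}
The columns of $S$ are intervals, and its compression is
\[
S'=\{(a,h)\in\Z^2\ |\ 0\le h<ca,\ \ h+\theta a<\kappa\}.
\]
\end{Lem}

\begin{proof}
Column $a$ is empty if $a\le0$. For $a\ge1$ it consists of the integers $j\ge0$ with
\[
\kappa-\theta a-ca<j<\kappa-\theta a .
\]
This real interval has integer length $ca$ and irrational endpoints. Its integer points are therefore the $ca$ largest integers below $\kappa-\theta a$. The number of nonnegative ones is $\min\{ca,\lceil\kappa-\theta a\rceil_+\}$, which is the size of column $a$ of $S'$.
\end{proof}

Let $\tilde S$ be the image of $S'$ under $(a,h)\mapsto(i,h)=(a-bh,h)$. For $g\ge0$ define
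\[
L_g=\alpha\bigl(\sigma(g+1)-\kappa\bigr),\qquad R_g=\frac{\kappa-\sigma g}{\theta}.
\]

\begin{Lem}
\label{lem:second}
Column $i$ of $\tilde S$ is the interval given by
\begin{equation}
\label{eq:column}
h\ge\max\{0,1-ci\},\qquad \sigma h+\theta i<\kappa .
\end{equation}
The compression of $\tilde S$ is
\[
S''=\{(i,g)\in\Z^2\ |\ g\ge0,\ \ L_g<i<R_g\}.
\]
Every $L_g$ is irrational, and
\begin{equation}
\label{eq:progression}
R_g-L_g=\Lambda-rg,\qquad\text{where }\Lambda=\kappa\sqrt{Dr}+\alpha-b .
\end{equation}
\end{Lem}

\begin{proof}
Substitute $a=i+bh$ in the definition of $S'$. The inequality $h<ca$ becomes $h<ci+2h$, that is, $h\ge1-ci$. The inequality $h+\theta a<\kappa$ becomes $\sigma h+\theta i<\kappa$. This proves \eqref{eq:column}.

For $g\ge0$, the point $(i,g)$ lies in the compression if and only if $\sigma h+\theta i<\kappa$ holds both for $h=g$ and for $h=g+1-ci$. The first condition is $i<R_g$. By \eqref{eq:identities} the second is $\sigma(g+1)-i/\alpha<\kappa$, that is, $i>L_g$.

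Using \eqref{eq:identities} again,
\[
L_g=b(g+1)-\alpha(\kappa+g+1),\qquad R_g=D\kappa-(D+b)g+\alpha(\kappa-g).
\]
So $L_g$ is irrational, and $R_g-L_g=(2\alpha+D)\kappa+\alpha-b-(D+2b)g$.
\end{proof}

Let $\ell_g$ be the number of points in row $g$ of $S''$. Compression preserves cardinality, so $\sum\ell_g=\#S$. Now let $m\ge 0$ be an integer. An open real interval with irrational left endpoint contains at least $m$ integers if its length is at least $m$, and at most $m$ if its length is at most $m$. By \eqref{eq:progression}, for every integer $M$,
\begin{equation}
\label{eq:dichotomy}
\begin{aligned}
\Lambda\ge M&\ \Longrightarrow\ \ell_g\ge(M-rg)_+\ \text{ for all }g\ge0,\\
\Lambda< M&\ \Longrightarrow\ \ell_g\le(M-rg)_+\ \text{ for all }g\ge0.
\end{aligned}
\end{equation}

\begin{Pro}
\label{pro:sector}
If $\I$ is balanced of order $r$, then $\rk(S,\I)=\min\{\#S,\len\I\}$.
\end{Pro}

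\begin{proof}
Let $M$ be the weight of $\I$. Lemmas \ref{lem:compress}, \ref{lem:first}, \ref{lem:second} and \ref{lem:rows} give
\[
\rk(S,\I)\ge\rk(S',\I)=\rk(\tilde S,\I)\ge\rk(S'',\I)\ge\sum_{g\ge0}\min\{\ell_g,(M-rg)_+\}.
\]
By \eqref{eq:dichotomy} and \eqref{eq:length}, the last sum is $\min\{\#S,\len\I\}$. The rank cannot be larger.
\end{proof}

\begin{Exa}
Take $n=11$ and $d=10$, so that $\alpha=(\sqrt{99}-9)/2=0.4749\ldots$ The nonempty rows of $S''$ are $\{-1,\dots,31\}$, $\{0,\dots,21\}$ and $\{0,\dots,10\}$. They have $33$, $22$ and $11$ elements, exactly the numbers of conditions imposed on them by eleven triple points.
\end{Exa}

\subsection{The vertex}
\label{sec:vertex}

If $3\mid d$, the vertex $(0,\kappa)$ of the sector is a lattice point; put $\bar S=S\cup\{(0,\kappa)\}$. For $c=1$, the space $V(S')$ is, up to a factor, invariant under a group of translations that moves the function coming from the vertex. We use this to replace that function by a more convenient one.

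\begin{Pro}
\label{pro:vertex}
Assume that $c=1$, that $3\mid d$, and that the characteristic of $k$ is zero or at least $\kappa$. If $\I$ is balanced of order $r$ and $\#S<\len\I$, then $\rk(\bar S,\I)=\#S+1$.
\end{Pro}

\begin{proof}
Here $b=2$ and $\alpha>1/2$. Let $M$ be the weight of $\I$. Since $\#S<\len\I$, we are in the second case of \eqref{eq:dichotomy}, and there is a least $g\ge0$ with $\ell_g<M-rg$. Put $i_0=\lfloor L_g\rfloor$.

\emph{Step 1: $i_0\le0$, and column $i_0$ of $S''$ has exactly $g$ points.}
If $g=0$, then $L_0=2-\alpha(\kappa+1)<1$, and the column is empty because $i_0<L_0$. Suppose $g\ge1$. Then $\ell_{g-1}\ge M-rg+r\ge r+1$, so $R_{g-1}-L_{g-1}>r$, and $R_g>L_g$ by \eqref{eq:progression}. By \eqref{eq:identities},
\[
L_g=\alpha\sigma-\alpha\theta R_g<2-\alpha-(1-\alpha)L_g ,
\]
whence $L_g<1$. Moreover $L_g-L_{g-1}=2-\alpha>1$, so
\[
L_{g-1}<i_0<L_g<R_g<R_{g-1}.
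\]
Thus $(i_0,g-1)\in S''$ and $(i_0,g)\notin S''$.

\emph{Step 2: $\rk(S'\cup\{(i_0,0)\},\I)=\#S+1$.}
The automorphism that carries $S'$ to $\tilde S$ fixes $(i_0,0)$. Put $h_0=1-i_0\ge1$. By \eqref{eq:column} and step 1, column $i_0$ of $\tilde S\cup\{(i_0,0)\}$ corresponds to the space
\[
W_{i_0}=\langle 1,\ y^{h_0},\dots,y^{h_0+g-1}\rangle
\]
of dimension $g+1$. Dividing it by $y^{h_0}$ gives the span of $y^{-h_0}$ and the polynomials of degree less than $g$. Hence $W_{i_0}$ satisfies the assumption of lemma \ref{lem:compress} provided that the coefficient of $(y-1)^g$ in $y^{-h_0}$, namely
\[
\binom{-h_0}{g}=(-1)^g\binom{h_0+g-1}{g},
\]
is nonzero in $k$. This is clear for $g=0$. For $g\ge1$, the integer $h_0+g-1$ is the second coordinate of a point of $S'$, so it is less than $\kappa$. The coefficient is then nonzero by the hypothesis on the characteristic.

The compression of $\tilde S\cup\{(i_0,0)\}$ is $S''\cup\{(i_0,g)\}$. For every $g'$, its row $g'$ is an interval with at most $(M-rg')_+$ elements. Lemmas \ref{lem:compress} and \ref{lem:rows} now give the claim.

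\emph{Step 3: replacing $(i_0,0)$ by the vertex.}
Make the birational change of coordinates $X=x$, $Y=xy$. Then $V(S')=X\,W$, where
\[
W=\bigl\langle X^mY^h\ \big|\ m,h\ge0,\ \ h+\theta(m+h+1)<\kappa\bigr\rangle .
\]
By step 2, for a general placement of $\I$ in the $(X,Y)$-plane the map $\rho$ is injective on $W\oplus kX^{-h_0}$. Fix such a placement, with no point on $X=0$.

The image of $k[X]$ in $\bigoplus R/I_i$ is an algebra $k[X]/(P)$ with $P(0)\ne0$, so it contains the image of $X^{-h_0}$. This algebra is spanned by the images of the functions $(X-\gamma)^{-1}$, where $\gamma\in k$ and $P(\gamma)\ne0$. Indeed, a nontrivial relation among $\deg P$ of them would give a nonzero polynomial of degree less than $\deg P$ divisible by $P$.

Since the image of $X^{-h_0}$ is not in $\rho(W)$, neither is the image of some $(X-\gamma)^{-1}$. For this $\gamma$, the space $W\oplus k(X-\gamma)^{-1}$ has generic rank $\#S+1$. But $W$ is invariant under $X\mapsto X+\gamma$. By lemma \ref{lem:rank}, the space $W\oplus kX^{-1}$ has the same generic rank, and so does
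\[
X\,(W\oplus kX^{-1})=V\bigl(S'\cup\{(0,0)\}\bigr).
\]
As $S'\cup\{(0,0)\}$ is the compression of $\bar S$, lemma \ref{lem:compress} ends the proof.
\end{proof}

\begin{Rem}
\label{rem:limit}
The two compressions alone cannot dispose of the vertex. Applied to $\bar S$, they give a set whose column $0$ has $\lceil\kappa/\sigma\rceil$ points. Adding the last two identities in \eqref{eq:identities} shows that $\sigma=\sqrt{r/D}=\sqrt n/3$. So if $d>e\sqrt n$, the limit contains $y^e$, which vanishes to order $e$ at all the points used in lemma \ref{lem:rows}. For $c=2$ we have no substitute for the translation in step 3, and in small characteristic the binomial coefficient in step 2 may vanish.
\end{Rem}

\subsection{Assembling the sectors}
\label{sec:end}

\begin{proof}[Proof of theorem \ref{thm:clusters}]
Take $\alpha$ as in section \ref{sec:sector} and $T$ as in proposition \ref{pro:triangle}. For $0\le l<q$ put
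\[
S_l=\{(a,j)\in\Z^2\ |\ j\ge0,\ \ (\alpha+lD)(\kappa-j)<a<(\alpha+lD+D)(\kappa-j)\}.
\]
Since $D\kappa$ is an integer, $(a,j)\mapsto(a-lD(\kappa-j),j)$ is an affine automorphism of $\Z^2$. It carries $S_l$ onto $S_0=S$.

Let $\varepsilon=1$ if $3\mid d$, and $\varepsilon=0$ otherwise. As $\alpha$ is irrational, $T$ is the disjoint union of the $S_l$ and, if $\varepsilon=1$, of the vertex $(0,\kappa)$. Write $S_0^*$ for $\bar S$ if $\varepsilon=1$, and for $S$ otherwise.

Let $\I_0,\dots,\I_{q-1}$ be the balanced types that make up $\I$. By \eqref{eq:length} they have a common length $\ell$. Hence
\[
\dim P_d=q\,\#S+\varepsilon,\qquad \chi=q(\#S-\ell)+\varepsilon .
\]
If $q=3$, then for small $\delta>0$ the affine function $a-(\alpha+D)(\kappa-j)-\delta$ separates $S_0^*$ from $S_1\cup S_2$, and $a-(\alpha+2D)(\kappa-j)$ separates $S_1$ from $S_2$. So for both values of $q$, proposition \ref{pro:triangle} and lemma \ref{lem:cut} give
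\begin{equation}
\label{eq:total}
\rk(P_d,\I)\ge\rk(S_0^*,\I_0)+\sum_{l=1}^{q-1}\rk(S,\I_l).
\end{equation}
By proposition \ref{pro:sector}, each of the $q$ terms on the right is at least $\min\{\#S,\ell\}$. Therefore
\[
\nu\le q(\#S-\ell)_++\varepsilon=\max\{\chi,\varepsilon\}.
\]
Since $\nu\ge\max\{\chi,0\}$, this proves the first two claims. It also proves the third, unless $\varepsilon=1$ and $\chi\le0$.

In that case $\#S<\ell$, and proposition \ref{pro:vertex} gives $\rk(S_0^*,\I_0)=\#S+1$. The right-hand side of \eqref{eq:total} is then $q\,\#S+1=\dim P_d$, so $\nu=0$.
\end{proof}

\end{document}
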